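\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb}
\usepackage{cite}

\numberwithin{equation}{section}

\newcommand{\td}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\bx}{\mathbf{x}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Random Polynomial Equations on the Sphere]{The Satisfiability Threshold for Random Polynomial Equations on the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when $n$ independent isotropic Gaussian equations have a common real solution on the unit sphere of $\R^N$, for $n$ proportional to $N$. We obtain the exact satisfiability threshold, the typical volume of the solution set below it, and the least squares error above it. For square systems, this gives the typical number of real roots. The proof splits one coordinate off the sphere for a cavity computation, and then turns approximate solutions into exact ones by revealing the disorder in stages. The threshold is evaluated explicitly for quadratic forms, and for square systems of forms of any fixed degree.
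\end{abstract}
\maketitle

\section{Introduction}

A generic system of polynomial equations has a number of complex solutions that is fixed by its degrees, while the number of real solutions depends on the coefficients and may be zero. It is therefore natural to ask what happens for random coefficients. The standard rotation invariant model, whose mean number of roots was computed by Shub and Smale \cite{ShubSmale} in the homogeneous case, is
\begin{equation}\label{eq:system}
H_i(\sigma)=b_i,\qquad 1\le i\le n,\qquad \sigma\in S^{N-1}.
\end{equation}
Here $S^{N-1}$ is the unit sphere of $\R^N$, and the $H_i$ are independent spherical spin glass Hamiltonians,
\begin{equation}
H_i(\sigma)=\sum_{p\ge1}\beta_p\sum_{j_1,\ldots,j_p}g^{i}_{j_1,\ldots,j_p}\sigma_{j_1}\cdots\sigma_{j_p},
\end{equation}
with i.i.d.\ $N(0,1)$ coefficients. Each $H_i$ has covariance $\xi(\sigma\cdot\sigma')$, where $\xi(q)=\sum_{p\ge1}\beta_p^2q^p$.

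When $n$ is proportional to $N$, \eqref{eq:system} is a continuous constraint satisfaction problem, and one expects its solutions to disappear at a critical value of $|b|^2/n$. Fyodorov \cite{Fyodorov} studied a least squares problem of this type by the replica method, and Fyodorov and Tublin \cite{FyoTub} treated linear equations. Urbani \cite{Urbani} used the quadratic case as a model for the rigidity of tissues and predicted replica symmetry breaking. Kent-Dobias \cite{KentDobias} made further predictions on the threshold and on the topology of the solution set.

On the rigorous side, Subag \cite{Subag} showed that the volume of the solution set concentrates around its mean when there are no constant or linear terms. For general $b$, Montanari and Subag \cite{MonSub1} bounded the threshold from below by a second moment argument, and from above by Gaussian comparison and the Kac--Rice formula. These bounds do not match in general. They also analyzed a Hessian descent algorithm, which they recently proved to be optimal among Lipschitz algorithms \cite{MonSub2}. The location of the satisfiability threshold itself has remained open.

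Parisi formulas have recently been proved for the closely related perceptron models \cite{OpenAI,ChenMourratPerc}. For a system of equations, however, a free energy only detects points whose error is small compared with $\sqrt N$. The Jacobian is singular at some points of the sphere, so such an approximate solution need not be near an exact one.

In this paper we locate the threshold for exact solutions, up to and including the square case $n=N-1$, and we compute how many solutions there typically are. We work under the following hypotheses.

\begin{ass}\label{asmp}
\leavevmode
\begin{itemize}
\item The series $\xi$ has radius of convergence greater than $1$, and $\beta_p\ne0$ for some $p\ge2$.
\item As $N\to\infty$, $n/N\to\alpha\in(0,\infty)$. The vector $b\in\R^n$ is deterministic, and $|b|^2/n\to v\in[0,\infty)$.
\end{itemize}
\end{ass}

By conditioning, our results also apply when the $b_i$ are independent $N(0,v)$ variables, as in \cite{MonSub1}. We write $F=H-b:S^{N-1}\to\R^n$.

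\subsection{Main Results}

Let $\mathcal L$ be the set of continuous, concave, nonincreasing functions $L:[0,1]\to(0,\infty)$. For any continuous function $L$, put
\begin{equation}
K_L(q)=\xi'(q)L(q)+\int_q^1\xi''(t)L(t)\,\td t.
\end{equation}
For $\alpha\le1$, define
\begin{equation}\label{eq:vstar}
v_*(\alpha)=\inf_{L\in\mathcal L}K_L(0)\int_0^1\left(\frac1{\alpha L(q)}-\frac{\xi'(q)}{K_L(q)}\right)\td q.
\end{equation}

\begin{thm}\label{thm:threshold}
Suppose that Assumption \ref{asmp} holds and $n\le N-1$. The probability that \eqref{eq:system} has a solution tends to $1$ if $v<v_*(\alpha)$, and to $0$ if $v>v_*(\alpha)$.
\end{thm}

For $n\ge N$ there is almost surely no solution. For $n\le N-1$ the solution set is almost surely empty or a smooth manifold of dimension $N-1-n$. Let $\mathcal V_N$ be its volume, divided by the volume of the unit sphere of the same dimension. Thus $2\mathcal V_N$ is the number of real roots of a square system. The Kac--Rice formula gives $\E\mathcal V_N=(\xi'(1)/\xi(1))^{n/2}e^{-|b|^2/2\xi(1)}$, but this need not be the typical value.

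Let $\mathcal M$ be the set of finitely supported probability measures on $[0,1)$. For a probability measure $\zeta$ on $[0,1]$, let $L_\zeta(q)=\int_q^1\zeta([0,t])\,\td t$. With $L=L_\zeta$, define
\begin{equation}\label{eq:Sigma}
\Sigma=\frac12\inf_{\zeta\in\mathcal M}\left\{(1-\alpha)\int_0^1\Big(\frac1L-\frac1{1-q}\Big)\td q+\alpha\int_0^1\Big(\frac1L-\frac{\xi'}{K_L}\Big)\td q-\frac{\alpha v}{K_L(0)}\right\}.
\end{equation}

\begin{thm}\label{thm:volume}
Suppose that Assumption \ref{asmp} holds, $n\le N-1$ and $v<v_*(\alpha)$. Then $\Sigma$ is finite, it is positive if $\alpha=1$, and $\frac1N\log\mathcal V_N\to\Sigma$ in probability.
\end{thm}

Above the threshold, we obtain the smallest possible error. Here $\alpha>1$ is allowed.

\begin{thm}\label{thm:gs}
Under Assumption \ref{asmp}, $\frac1N\min_\sigma|F(\sigma)|^2$ converges in probability to
\begin{equation}\label{eq:gs}
e_*=\sup_{L\in\mathcal L}\left\{\frac{\alpha v}{1+K_L(0)}+\int_0^1\Big(\frac{\alpha\xi'}{1+K_L}-\frac1L\Big)\td q\right\}.
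\end{equation}
\end{thm}

The variational problem \eqref{eq:vstar} can be solved in some basic cases.

\begin{thm}\label{thm:explicit}
If $\xi(q)=q^p$ with $p\ge3$ and $\alpha=1$, then $v_*(1)=\log p$, and $\Sigma=\frac12(\log p-v)$ for $v<\log p$. If $\xi(q)=q^2$, then for all $\alpha\le1$,
\begin{equation}\label{eq:quad}
v_*(\alpha)=\frac2\alpha\exp\left(-\int_0^1\frac{6\alpha s(1-s)}{2-3\alpha s^2+\alpha s^3}\,\td s\right).
\end{equation}
In particular, in the quadratic case $v_*(1)=\frac{27}4(2-\sqrt3)^{\sqrt3}\approx0.6897$.
\end{thm}

Since $\log 2\approx0.6931$, there is a range of $v$ in which a square quadratic system has exponentially many real roots on average and typically has none. Our theorems make no assertion about solvability at $v=v_*(\alpha)$.

We now outline the proofs. The first step is to compute the free energy of the Hamiltonian $-|F|^2/2\ep$. For the lower bound we use a cavity computation on the sphere, as Adhikari \cite{Adhikari} did for spin distributions. We write the sphere as the product of a rescaled smaller sphere and a cavity coordinate, introduce an auxiliary scale that is removed only after $N\to\infty$, and arrive at a Gaussian integral with quadratic exponent on a Ruelle probability cascade. Our auxiliary scale is the width of a window for the cavity coordinate, and our comparison step is Jensen's inequality; no theorem of \cite{Adhikari} is assumed. It turns out that removing a coordinate has the same effect as imposing one more linear equation. A single cascade computation therefore handles both the coordinates and the equations. The increments are then summed as in the Aizenman--Sims--Starr scheme \cite{ASS,ChenASS}.

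The upper bound is an interpolation in the manner of Guerra \cite{Guerra}, in which the equations are traded one at a time for an external field indexed by a cascade. Such fields were used for nonconvex models by Mourrat \cite{Mourrat}. The remainder has a sign because of a convexity property of the spherical entropy, related to the one used in \cite{ChenMourratSph}. This part of the paper is the closest to the work on perceptrons.

The main new step is the passage to exact solutions. We hold back a small part of the disorder and reveal it in $O(\log\log N)$ stages. At each stage, Newton's method corrects an approximate solution in the directions where the Jacobian is well conditioned. The few remaining equations are corrected by chance, at a small exponential cost. These lucky events are strongly correlated for different points, but a supermartingale argument shows that many of them occur with high probability.

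\section{The Cavity Inequality for the Sphere}

Let $\td\sigma$ be the uniform probability measure on the sphere and, for $\ep>0$, set
\[
Z_\ep=\int e^{-|F(\sigma)|^2/2\ep}\,\td\sigma.
\]
We will often use that, with probability at least $1-e^{-N}$,
\begin{equation}\label{eq:deriv}
\sup_{|\sigma|\le1}\|D^jH(\sigma)\|_{\mathrm{op}}\le C\sqrt N,\qquad j=0,1,2.
\end{equation}
This follows from Gaussian concentration and the decay of $\beta_p$, since the injective norm of a standard Gaussian element of $\R^n\otimes(\R^N)^{\otimes p}$ has mean at most $\sqrt n+p\sqrt N$.

For a probability measure $\nu$ with compact support in $[0,\kappa)$, define
\begin{equation}\label{eq:Lambda}
\lambda(t)=\int_t^\kappa\nu([0,s])\,\td s,\qquad \Lambda_\kappa(\nu)=\int_0^\kappa\Big(\frac1{\lambda(t)}-\frac1{\kappa-t}\Big)\td t.
\end{equation}
We have $\lambda(t)=\kappa-t-\int(s-t)_+\td\nu(s)$. Hence $\Lambda_\kappa(\nu)$ is nonnegative, nonincreasing in $\kappa$, and unchanged when $\kappa$ and $\nu$ are dilated together. It is Lipschitz for the Wasserstein distance on measures supported in a fixed compact subset of $[0,\kappa)$.

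Let $\psi=v+\xi$ and $\kappa=\psi(1)+\ep$. Since $K_{L_\zeta}(q)=\int_q^1\xi'(t)\zeta([0,t])\,\td t$, a change of variables gives
\begin{equation}\label{eq:Gamma}
\Gamma_\ep(\zeta):=\Lambda_\kappa(\psi_\#\zeta)+\log\frac\kappa\ep=\frac v{\ep+K_{L_\zeta}(0)}+\int_0^1\frac{\xi'}{\ep+K_{L_\zeta}}\,\td q,
\end{equation}
where $\psi_\#\zeta$ is the image of $\zeta$ under $\psi$.

\begin{thm}\label{thm:free}
Under Assumption \ref{asmp}, $\frac1N\log Z_\ep$ converges in probability to
\[
P_\ep=\frac12\inf_{\zeta\in\mathcal M}\{\Lambda_1(\zeta)-\alpha\Gamma_\ep(\zeta)\}.
\]
\end{thm}

We prove the lower bound in this section and the upper bound in the next. The law of $Z_\ep$ depends on $b$ only through $|b|$. By \eqref{eq:deriv}, changing $|b|$ by $o(\sqrt N)$ changes $\log Z_\ep$ by $o(N)$. For the proof of Theorem \ref{thm:free} we may thus take the $b_i$ to be i.i.d.\ $N(0,v)$. The $F_i$ are then independent centered fields with covariance $\psi(\sigma\cdot\sigma')$.

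The squared gradient of $\log Z_\ep$ in the Gaussian coefficients is at most $\ep^{-2}\psi(1)\langle|F|^2\rangle$, where $\langle\cdot\rangle$ is the Gibbs average. Tilting a measure by a decreasing function of $|F|^2$ lowers the mean of $|F|^2$, so $\E\langle|F|^2\rangle\le n\psi(1)$. The Poincar\'e inequality gives
\begin{equation}\label{eq:var}
\operatorname{Var}(\log Z_\ep)\le CN.
\end{equation}
It is therefore enough to study $\E\log Z_\ep$.

\subsection{Adding an Equation}

For $\bx=(x_p)_{p\ge1}$, consider the usual perturbation
\[
X_{\bx}(\sigma)=N^{2/5}\sum_{p\ge1}2^{-p}x_pX_p(\sigma),
\]
where the $X_p$ are independent Gaussian fields with covariances $(\sigma\cdot\sigma')^p$. Adding it to a Hamiltonian changes the expected log partition function by $O(N^{4/5})$. We write $\E_{\bx}$ for the average over i.i.d.\ $x_p$ uniform on $[1,2]$.

\begin{lm}\label{lm:add}
Let $\mu_N$ be a random finite measure on a unit sphere of any dimension, independent of the $X_p$. Suppose that $\varphi=\log\int e^{X_{\bx}}\td\mu_N$ satisfies $\E|\varphi-\E\varphi|\le C\sqrt N$ for all $\bx\in[0,3]^{\mathbb N}$. Let $\langle\cdot\rangle$ be the associated Gibbs average, and let $\zeta_{\bx}$ be the law of $(\sigma^1\cdot\sigma^2)_+$ under $\E\langle\cdot\rangle$. If $g$ is an independent centered Gaussian field with covariance $\psi(\sigma\cdot\sigma')$, then
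\begin{equation}\label{eq:add}
\lim_{N\to\infty}\E_{\bx}\Big|\E\log\big\langle e^{-g(\sigma)^2/2\ep}\big\rangle+\frac12\Lambda_\kappa(\psi_\#\zeta_{\bx})+\frac12\log\frac\kappa\ep\Big|=0.
\end{equation}
The same holds with $\psi(q)=q$ and $\kappa=1+\ep$.
\end{lm}
\begin{proof}
By \cite[Thm 3.2]{Panchenkobook}, the Ghirlanda--Guerra identities hold asymptotically on average over $\bx$ whenever the fluctuations of $\varphi$ are of smaller order than the square of the amplitude $N^{2/5}$. That theorem is stated for the hypercube, but its proof only uses that the self-overlap is constant.

The quantity inside the absolute value in \eqref{eq:add} is bounded. If \eqref{eq:add} failed, we could therefore choose $\bx=\bx_N$ along a subsequence so that this quantity stays away from $0$, while the overlap array converges in law to an array satisfying the identities. Such an array is nonnegative and ultrametric \cite{PanchenkoUltra}. If $\zeta$ is the law of one overlap and $\zeta_i\to\zeta$ are finitely supported, its off-diagonal part is the limit in law of the arrays of the Ruelle cascades with overlap laws $\zeta_i$ \cite[Thms 2.13, 2.14, 2.16, 2.17]{Panchenkobook}.

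The moments of $W=\langle e^{-g^2/2\ep}\rangle\in[0,1]$ are expectations of continuous functions of finitely many overlaps. Also $0\le-\log W\le\langle g^2\rangle/2\ep$, which is bounded in $L^2$. So $\E\log W$ is a continuous function of the law of the array. For the cascade with overlap law $\zeta_i$ and diagonal $1$, it equals $-\frac12\Lambda_\kappa(\psi_\#\zeta_i)-\frac12\log(\kappa/\ep)$ by Lemma \ref{lm:cascade}. Letting $i\to\infty$ gives a contradiction.
\end{proof}

Since the sequence $\mu_N$ is arbitrary, the convergence is uniform over any family of measures with a common constant $C$.

\subsection{Removing a Coordinate}

The next lemma compares a measure on the sphere with its restriction to a random equator. For $\eta>0$, let $\omega_\eta(z)=\sqrt{(1+\eta)/\eta}\,e^{-z^2/2\eta}$.

\begin{lm}\label{lm:slice}
There is a sequence $\delta_d\to0$ with the following property. Let $d\ge3$, let $\varrho$ be a positive continuous probability density on $S^{d-1}$, and let $g$ be a standard Gaussian vector in $\R^d$. Let $\bar\varrho(g)$ be the average of $\varrho$ over $S^{d-1}\cap g^\perp$. Then, for every $\eta>0$,
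\[
\E\log\bar\varrho(g)\le\E\log\int\omega_\eta(g\cdot\sigma)\varrho(\sigma)\,\td\sigma+\delta_d.
\]
\end{lm}
\begin{proof}
Call the last integral $W_\eta(g)$. Write $\sigma=\sqrt{1-s^2}\,\hat\sigma+sg/|g|$, with $\hat\sigma$ on the equator. In these coordinates $\td\sigma$ is the product measure $c_d(1-s^2)^{(d-3)/2}\td s\,\td\hat\sigma$, where $c_d\sim\sqrt{d/2\pi}$. Consequently
\[
\lim_{\eta\to0}W_\eta(g)=\frac{\sqrt{2\pi}\,c_d}{|g|}\,\bar\varrho(g),
\]
and $W_\eta(g)\ge c\,(\min\varrho)/(1+|g|)$ for $\eta\le1$.

Let $\eta'<\eta$, $a=(1+\eta')/(1+\eta)$, and let $g'$ be an independent copy of $g$. A Gaussian integration gives $W_\eta(g)=\E_{g'}W_{\eta'}(\sqrt a\,g+\sqrt{1-a}\,g')$. By Jensen's inequality, $\E\log W_\eta\ge\E\log W_{\eta'}$. We let $\eta'\to0$ and apply Fatou's lemma. This proves the claim with $\delta_d=\E\log|g|-\log(\sqrt{2\pi}\,c_d)$, which tends to $0$.
\end{proof}

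\subsection{The Double Limit}

We now prove the lower bound in Theorem \ref{thm:free}. Fix $\eta>0$. For $2\le d\le N$ and $0\le j\le2\alpha N$, let
\[
\Phi(d,j)=\E_{\bx}\E\log\int_{S^{d-1}}\exp\Big(X_{\bx}(\sigma)-\frac1{2\ep}\sum_{i\le j}F_i(\sigma)^2\Big)\td\sigma.
\]
The amplitude of the perturbation is $N^{2/5}$ for every $d$. With the Gibbs average of this system, put
\[
A(d,j)=\E_{\bx}\E\log\big\langle e^{-F_{j+1}^2/2\ep}\big\rangle,\qquad B(d,j)=-\E_{\bx}\E\log\langle\omega_\eta(g\cdot\sigma)\rangle.
\]
Both are bounded uniformly in $d,j,N$. The restriction of the system to an independent equator has the law of the system in dimension $d-1$. Hence, by Lemma \ref{lm:slice},
\begin{equation}\label{eq:increments}
\Phi(d,j+1)-\Phi(d,j)=A(d,j),\qquad \Phi(d,j)-\Phi(d-1,j)\ge B(d,j)-\delta_d.
\end{equation}
The proof of \eqref{eq:var} applies to all these systems. We may thus use Lemma \ref{lm:add} for both $A$ and $B$, with the same measure $\zeta_{\bx}$. Uniformly in $d$ and $j$, this gives
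\[
B(d,j)+\alpha A(d,j)\ge P_{\ep,\eta}-o(1),\qquad P_{\ep,\eta}:=\frac12\inf_\zeta\{\Lambda_{1+\eta}(\zeta)-\alpha\Gamma_\ep(\zeta)\}.
\]
The infimum is over probability measures on $[0,1]$, or equivalently over the finitely supported ones.

To sum the increments, interpolate $\Phi(d,\cdot)$ linearly. Let $\bar\Phi_d$ be its average over $[\alpha d,\alpha d+\sqrt N]$, and let $\bar A_d,\bar B_d$ be the averages of $A(d,\cdot),B(d,\cdot)$ over the integers in this interval. From \eqref{eq:increments},
\[
\bar\Phi_d-\bar\Phi_{d-1}\ge\bar B_d+\alpha\bar A_{d-1}-\delta_d-CN^{-1/2}.
\]
We have $\bar\Phi_2=o(N)$ and $\bar\Phi_N=\E\log Z_\ep+o(N)$. Summing over $d$ gives $\liminf\frac1N\E\log Z_\ep\ge P_{\ep,\eta}$.

It remains to let $\eta\to0$. If $\zeta'$ is the image of a finitely supported $\zeta$ under $q\mapsto q/(1+\eta)$, then $\zeta'\in\mathcal M$, $\Lambda_{1+\eta}(\zeta)=\Lambda_1(\zeta')$, and $|\Gamma_\ep(\zeta)-\Gamma_\ep(\zeta')|\le C_\ep\eta$. So $P_{\ep,\eta}\ge P_\ep-C_\ep\eta$, and
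\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}\frac1N\E\log Z_\ep\ge P_\ep.
\end{equation}

\section{Comparison with Finite Replica Symmetry Breaking}

In this section we show that every $\zeta\in\mathcal M$ gives an upper bound on the free energy. We then study the formula as $\ep\to0$.

\subsection{The Upper Bound}

Fix $\zeta\in\mathcal M$, with quantile function $q(u)$, $0\le u<1$. Let $\lambda$ be the function \eqref{eq:Lambda} for $\nu=\psi_\#\zeta$, and define
\[
h(u)=\xi'(q(u))\int_0^{\psi(q(u))}\lambda(t)^{-2}\,\td t.
\]
This is a nonnegative, nondecreasing step function. Let $\zeta'$ be any probability measure on $[0,1]$, with quantile function $q'$. Lemma \ref{lm:convex} and the convexity of $\psi$ on $[0,1]$ give
\begin{equation}\label{eq:tangent}
\Gamma_\ep(\zeta')\ge\Gamma_\ep(\zeta)+\int_0^1h\,(q'-q)\,\td u.
\end{equation}

We use the notation of Appendix \ref{appendix}. Let $(w_\gamma)$ be the cascade whose parameters are the jump points of $q$, and let $h_0\le\cdots\le h_r$ be the values of $h$. Let $Y_\gamma\in\R^N$ have independent Gaussian coordinates with covariance $h_{\gamma\wedge\gamma'}$. For $0\le j\le n$ and $0\le t\le2n$, set
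\[
\Psi(j,t)=\E_{\bx}\E\log\sum_\gamma w_\gamma\int\exp\Big(\sqrt t\,Y_\gamma\cdot\sigma-\frac{th_r}2+X_{\bx}(\sigma)-\frac1{2\ep}\sum_{i\le j}F_i(\sigma)^2\Big)\td\sigma.
\]
Given the weights $w$, the logarithm has variance $O(N)$, as in \eqref{eq:var}. By \eqref{eq:rpc}, its conditional mean given $w$ is within $O(1)$ of a constant in $L^1$. Thus Lemma \ref{lm:add} applies to the marginal of $\sigma$, and uniformly in $j,t$,
\[
A(j,t):=\Psi(j+1,t)-\Psi(j,t)=-\tfrac12\E_{\bx}\Gamma_\ep(\zeta_{\bx})+o(1).
\]
Under $\E\langle\cdot\rangle$, the variable $h_{\gamma^1\wedge\gamma^2}$ has quantile function $h$. Let $q_{\bx}$ be the quantile function of $\zeta_{\bx}$. Gaussian integration by parts and the rearrangement inequality give
\[
B(j,t):=-\partial_t\Psi(j,t)=\frac12\E_{\bx}\E\langle h_{\gamma^1\wedge\gamma^2}\,\sigma^1\cdot\sigma^2\rangle\le\frac12\E_{\bx}\int_0^1h\,q_{\bx}\,\td u.
\]
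By \eqref{eq:tangent}, we conclude that $A+B\le-\frac12\Gamma_\ep(\zeta)+\frac12\int hq+o(1)$.

Let $\bar\Psi_j$ be the average of $\Psi(j,\cdot)$ over $[n-j,n-j+\sqrt N]$. As $A$ and $B$ are bounded, $\bar\Psi_{j+1}-\bar\Psi_j$ is the average of $(A+B)(j,\cdot)$ over this interval, up to $O(N^{-1/2})$. Summing over $j<n$,
\[
\E\log Z_\ep\le\Psi(0,\alpha N)+\frac{\alpha N}2\Big(\int hq-\Gamma_\ep(\zeta)\Big)+o(N).
\]
Lemma \ref{lm:linear}, applied to $\alpha h$, shows that $\Psi(0,\alpha N)\le\frac N2(\Lambda_1(\zeta)-\alpha\int hq)+o(N)$. Therefore $\limsup\frac1N\E\log Z_\ep\le\frac12(\Lambda_1(\zeta)-\alpha\Gamma_\ep(\zeta))$. Together with \eqref{eq:lower}, this proves Theorem \ref{thm:free}.

\subsection{The $\ep\to0$ Limit}

We will use that, since $L_\zeta\le1-q$, for every $a>0$,
\begin{equation}\label{eq:shift}
\int_0^1\frac{\td q}{L_\zeta+a}\le\Lambda_1(\zeta)+\log(1+1/a).
\end{equation}

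\begin{proof}[Proof of Theorem \ref{thm:gs}]
Let $E_N=\min|F|^2$. Integrating over a cap of radius $\ep$ around a minimizer and using \eqref{eq:deriv}, we get $(c\ep)^Ne^{-E_N/2\ep}\le Z_\ep\le e^{-E_N/2\ep}$ with high probability, for $\ep\le1$. So it suffices to show that $-2\ep P_\ep\to e_*$.

Let $\mathcal E(L)=v/(1+K_L(0))+\int\xi'/(1+K_L)$, which is a nonincreasing function of $L$. By \eqref{eq:Gamma},
\[
-2\ep P_\ep=\sup_{\zeta\in\mathcal M}\{\alpha\mathcal E(L_\zeta/\ep)-\ep\Lambda_1(\zeta)\}.
\]
If $L\in\mathcal L$ is piecewise linear, then $\min(\ep L,1-q)=L_\zeta$ for some $\zeta\in\mathcal M$. For this $\zeta$ we have $\ep\Lambda_1(\zeta)\le\int1/L$ and $\mathcal E(L_\zeta/\ep)\ge\mathcal E(L)$. By density, $-2\ep P_\ep\ge e_*$.

Conversely, given $\zeta$, take $L=L_\zeta/\ep+\ep\in\mathcal L$. Then $\mathcal E(L)\ge\mathcal E(L_\zeta/\ep)-C\ep$, and \eqref{eq:shift} gives $\int1/L\le\ep\Lambda_1(\zeta)+\ep\log(1+\ep^{-2})$. Hence $-2\ep P_\ep\le e_*+o(1)$.
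\end{proof}

If $v>v_*(\alpha)$, there is $L\in\mathcal L$ with $\alpha v/K_L(0)+\alpha\int\xi'/K_L>\int1/L$. A large multiple of $L$ makes the expression in \eqref{eq:gs} positive. So $e_*>0$, which proves the second half of Theorem \ref{thm:threshold}.

For the other half we need three properties of $\Sigma$. We write $\Sigma(\xi,v)$ when the parameters vary.

\begin{lm}\label{lm:Sigma}
Let $\alpha\le1$ and $v<v_*(\alpha)$.
\begin{enumerate}
\item $\Sigma$ is finite. If $\alpha=1$, then $2\Sigma\ge(v_*(1)-v)/\xi(1)$.
\item If $\beta_p\neq0$, then $\liminf_{\tau\to0}\Sigma(\xi-\tau^2q^p,v)\ge\Sigma(\xi,v)$.
\item As $\ep\downarrow0$, the quantity $P_\ep+\frac\alpha2\log\frac{\xi'(1)}\ep+\frac\alpha2\log\big(1+\frac\ep{\psi(1)}\big)$ decreases to $\Sigma$. This holds for every $v\ge0$.
\end{enumerate}
\end{lm}
\begin{proof}
Write
\[
I(L)=\int_0^1\Big(\frac1L-\frac{\xi'}{K_L}\Big)\td q=\int_0^1\frac{\int_q^1\xi''L}{L(q)K_L(q)}\,\td q\ge0.
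\]
If $L$ is nonnegative, concave and nonincreasing, then $\frac{1-t}{1-q}L(q)\le L(t)\le L(q)$ for $t\ge q$. It follows that $\xi(1)L\le K_L\le\xi'(1)L$.

(1) Let $L=L_\zeta$, $\ell=L(0)$, and $\tilde L=L+a\ell\in\mathcal L$ for a small $a>0$. By \eqref{eq:vstar},
\[
(1-\alpha)\int\frac1{\tilde L}+\alpha I(\tilde L)\ge\frac{\alpha v_*}{K_L(0)+a\ell\xi'(1)}.
\]
We have $L\ge\ell(1-q)$ and $K_{\tilde L}\ge\xi(1)\ell(1-q+a)$. The second expression for $I$ then gives $I(\tilde L)\le I(L)+Ca\ell^{-1}\log(1+1/a)$. With \eqref{eq:shift}, we find that the expression in braces in \eqref{eq:Sigma} is at least
\[
\frac{\alpha(v_*-v)-o_a(1)}{K_L(0)}-(1-\alpha)\log\Big(1+\frac1{a\ell}\Big),
\]
where $o_a(1)\to0$ as $a\to0$, uniformly in $\zeta$. For small fixed $a$ this is bounded below, because $K_L(0)\le\xi'(1)\ell$. If $\alpha=1$, we let $a\to0$ and use $K_L(0)\le\xi(1)$.

(2) Let $\delta=\tau^2/\beta_p^2$. On $[0,1]$, the derivatives of $\xi-\tau^2q^p$ lie between those of $(1-\delta)\xi$ and those of $\xi$. The second expression for $I$ shows that $\Sigma(\xi-\tau^2q^p,v)\ge(1-\delta)\Sigma(\xi,v/(1-\delta)^2)$. If $v=0$ we are done. Otherwise, we use that $\Sigma(\xi,\cdot)$ is concave and finite on $(0,v_*)$, hence continuous.

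(3) The identity $I(1-q)=\log(\xi'(1)/\xi(1))$ shows that the expression in braces in \eqref{eq:Sigma} equals
\[
\Lambda_1(\zeta)-\alpha\Lambda_{\psi(1)}(\psi_\#\zeta)+\alpha\log\frac{\xi'(1)}{\psi(1)}.
\]
By \eqref{eq:Gamma}, the quantity in (3) is half the infimum of the same expression with $\Lambda_{\psi(1)+\ep}$ in place of $\Lambda_{\psi(1)}$. Since $\Lambda_{\psi(1)+\ep}\uparrow\Lambda_{\psi(1)}$, the claim follows by exchanging two infima.
\end{proof}

\section{From Approximate to Exact Solutions}

We now prove Theorem \ref{thm:volume}, which contains the first half of Theorem \ref{thm:threshold}. Throughout this section, $n\le N-1$ and $v<v_*(\alpha)$.

Let $U$ be an independent, uniformly random subspace of $\R^N$ of dimension $n+1$. By Crofton's formula,
\begin{equation}\label{eq:crofton}
2\mathcal V_N=\E_U\#\{\sigma\in S^{N-1}\cap U:F(\sigma)=0\}.
\end{equation}
On $S^{N-1}\cap U$ the system is square. Its Jacobian at a given point is an $n\times n$ matrix with i.i.d.\ $N(0,\xi'(1))$ entries, independent of the value of $F$ at that point.

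\subsection{The Upper Bound on the Volume}

Let $\Delta$ be the mean absolute value of the Jacobian determinant. The Kac--Rice formula \cite[Thms 6.2, 6.4]{AzaisWschebor}, applied to a linear system with its two roots, gives $\frac12|S^n|\Delta=(2\pi\xi'(1))^{n/2}$. Fix $\delta>0$ and write $\mathcal V_N=\mathcal V'+\mathcal V''$, where $\mathcal V''$ comes from the roots in \eqref{eq:crofton} at which the absolute determinant exceeds $e^{\delta N}\Delta$.

The absolute determinant is a multiple of a product of independent variables $\chi_1,\ldots,\chi_n$. So its $k$th moment is $\Delta^ke^{o(N)}$ for each fixed $k$. The Kac--Rice formula gives $\E\mathcal V''\le e^{CN-(k-1)\delta N+o(N)}$ for every $k$, and $\mathcal V''$ is negligible.

Next, write $H=\sqrt{1-s}\,H^0+\sqrt s\,H^1$ with independent copies $H^0,H^1$ of $H$, and put $\ep=s\xi(1)/(1-s)$. The Kac--Rice formula conditionally on $H^0$ gives
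\[
\E[\mathcal V'\mid H^0]\le e^{\delta N}\Big(\frac{\xi'(1)}{s\xi(1)}\Big)^{n/2}\int\exp\Big(-\frac1{2\ep}\Big|H^0(\sigma)-\frac b{\sqrt{1-s}}\Big|^2\Big)\td\sigma.
\]
We apply Theorem \ref{thm:free} to the integral, noting that $P_\ep$ is nonincreasing in $v$. For small $s$, Lemma \ref{lm:Sigma}(3) and Markov's inequality show that $\frac1N\log\mathcal V_N\le\Sigma+2\delta$ with high probability.

\subsection{Construction of Approximate Solutions}

Fix $p\ge2$ with $\beta_p\ne0$, and a small $\rho>0$. Constants $C$ do not depend on $\rho$. We take $N\to\infty$ first, and $o_\rho(1)$ denotes a quantity that then tends to $0$ with $\rho$. Set
\[
\tau_0=\rho^{100p^2},\qquad\tau_{k+1}=\tau_k^2,
\]
and let $k_N=O(\log\log N)$ be the first $k$ with $\tau_k\le N^{-10}$. Let $t_k=(\tau_k^2-\tau_{k+1}^2)^{1/2}$ for $k<k_N$, and $t_{k_N}=\tau_{k_N}$. Then $\tau_k/2\le t_k\le\tau_k$ and $\sum t_k^2=\tau_0^2$. We can therefore realize
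\[
F/\sqrt n=f_{k_N+1},\qquad f_{k+1}=f_k+t_k\hat f_k,
\]
where $\sqrt nf_0$ is our system with mixture $\xi_0=\xi-\tau_0^2q^p$ and right side $b$. The $\sqrt n\hat f_k$ are systems with mixture $q^p$ and right side $0$, and all of these are independent.

Let $M=N^N$, let $U_1,\ldots,U_M$ be independent copies of $U$, and put $S_j=S^{N-1}\cap U_j$. Near $\sigma\in S_j$ we use the chart
\[
\pi(z)=\frac{\sigma+z}{|\sigma+z|},\qquad z\in U_j\cap\sigma^\perp\cong\R^n.
\]
By \eqref{eq:deriv}, with high probability all the maps $f_k\circ\pi$ and $\hat f_k\circ\pi$ have first and second derivatives bounded by $C$ on $|z|\le1$.

\begin{lm}\label{lm:singular}
With high probability, the following holds for all $j\le M$, $\sigma\in S_j$ and $k\le k_N$. Let $s_1,\ldots,s_n$ be the singular values of the Jacobian of $f_k|_{S_j}$ at $\sigma$. Then $\#\{i:s_i<\lambda\}\le C\lambda n$ for all $\lambda\ge N^{-1/5}$. Moreover, for $k=0$,
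\[
\prod_i\max(s_i,\sqrt\rho)\ge(\xi_0'(1)/e)^{n/2}e^{-\rho n}.
\]
\end{lm}
\begin{proof}
First fix $j,\sigma,k$, and rescale the entries to have variance $1/n$. If more than $r$ singular values are at most $2\lambda$, then the first $n-r$ columns form a matrix with least singular value at most $2\lambda$. This least singular value exceeds $1-\sqrt{1-r/n}-\lambda$ with probability at least $1-e^{-n\lambda^2/2}$ \cite[Thm II.13]{DavSza}. Taking $r=\lceil6\lambda n\rceil$, we see that the mean number of singular values below $2\lambda$ is at most $C\lambda n$.

If $\chi$ is a Lipschitz function, then $\sum\chi(s_i)$ is a function of the standard Gaussian entries with the same Lipschitz constant. Take a $\lambda^{-1}$-Lipschitz $\chi$ between the indicators of $[0,\lambda]$ and $[0,2\lambda]$. The first bound then fails with probability at most $e^{-c\lambda^4n^2}\le e^{-cN^{6/5}}$. For the second bound, take $\chi(s)=\log\max(s,\sqrt\rho)$, and use that $\log s$ has mean $-1/2$ under the quarter circle law. The failure probability, with $\rho/2$ in the exponent, is at most $e^{-c_\rho N^2}$.

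Finally, take a union bound over $j$, $k$, dyadic $\lambda$, and an $N^{-1}$-net of $S_j$. There are $e^{O(N\log N)}$ terms. By \eqref{eq:deriv}, the singular values move by $O(1/N)$ between a point and the net.
\end{proof}

For each $j$, choose a maximal $5\rho$-separated subset of $S_j\cap\{|f_0|\le\tau_0^2\}$. We call a point of this subset, together with its label $j$, a \emph{particle}.

\begin{lm}\label{lm:particles}
With high probability there are at least $Me^{N(\Sigma-o_\rho(1))}$ particles. For small $\rho$, with high probability no ball of radius $2\rho$ in $\R^N$ contains more than $m=Me^{N(\Sigma-c_0)}$ particles, where $c_0>0$ does not depend on $\rho$.
\end{lm}
\begin{proof}
Let $\ep=\tau_0^5$. By Theorem \ref{thm:free} for $\xi_0$, and by Lemma \ref{lm:Sigma}, with high probability
\begin{equation}\label{eq:mass}
\int_{\{|f_0|\le\tau_0^2\}}e^{-n|f_0|^2/2\ep}\,\td\sigma\ge\big(\ep/\xi_0'(1)\big)^{n/2}e^{N(\Sigma-o_\rho(1))}.
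\end{equation}
Indeed, the rest of the sphere contributes at most $e^{-n/2\tau_0}$. Given $f_0$, the corresponding normalized integrals over the $S_j$ are i.i.d.\ in $[0,1]$, and their mean is the left side of \eqref{eq:mass}. As $M$ is superexponential, Chebyshev's inequality shows that their average also satisfies \eqref{eq:mass}.

We now bound the contribution of the points of $S_j$ within $5\rho$ of one particle. These lie in the chart $|z|\le6\rho$, where the normalized measure has density at most $|S^n|^{-1}=(n/2\pi e)^{n/2}e^{o(n)}$. Let $\phi=f_0\circ\pi$ and $J=D\phi(0)$. Let $V$ be spanned by the right singular vectors of $J$ with $s_i\ge\sqrt\rho$, and let $P$ be the orthogonal projection onto $JV$. The codimension of $V$ is $r\le C\sqrt\rho\,n$.

On each slice parallel to $V$, the derivative of $(J|_V)^{-1}P\phi$ is within $C\sqrt\rho$ of the identity. So $P\phi$ is injective on the slice, with Jacobian determinant at least $e^{-C\sqrt\rho\,n}\prod_i\max(s_i,\sqrt\rho)$. We use $|\phi|\ge|P\phi|$, change variables on each slice, and bound the volume of the set of slices by $(2\pi e/r)^{r/2}$. By Lemma \ref{lm:singular}, the contribution is at most
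\[
\frac{e^{C\sqrt\rho\,n}}{|S^n|}\Big(\frac{2\pi e}r\Big)^{r/2}\Big(\frac{2\pi\ep}n\Big)^{(n-r)/2}\Big(\frac e{\xi_0'(1)}\Big)^{n/2}\le\Big(\frac\ep{\xi_0'(1)}\Big)^{n/2}e^{Cn\sqrt\rho\log(1/\rho)}.
\]
By maximality these neighborhoods cover the domain of integration. This proves the first claim.

A ball of radius $2\rho$ contains at most one particle with each label. If $\alpha=1$, we may thus take $c_0=\Sigma>0$. If $\alpha<1$, we use that a given unit vector lies within $5\rho$ of $U$ with probability at most $C^N\rho^{N-1-n}$, since its squared distance to $U$ has a beta distribution. Apply Chebyshev's inequality and a union bound over a $\rho$-net of the sphere. With high probability, every ball of radius $2\rho$ meets at most $2MC^N\rho^{N-1-n}$ of the $S_j$. For small $\rho$ we may take $c_0=1$.
\end{proof}

\subsection{Improving a Single Approximate Solution}

In a chart, $\hat f_k(\pi(z))=g+Wz+O(|z|^2)$. The vector $g$ and the matrix $W$ are independent, with i.i.d.\ Gaussian entries of variances $1/n$ and $p/n$. The next lemma concerns this linear part.

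\begin{lm}\label{lm:step}
Let $t>0$ be small, let $N$ be large, and let $\lambda=\max(t^{1/20},N^{-1/5})$. Let $\phi$ be a deterministic map from the unit ball of $\R^n$ to $\R^n$, with $|\phi(0)|\le t^{6/5}$ and $\|D^2\phi\|\le C$. Suppose that $J=D\phi(0)$ has at most $C\lambda n$ singular values below $\lambda$. Put $\tilde\phi(z)=\phi(z)+t(g+Wz)$. With probability at least $\exp(-C'n\lambda\log(1/t))$, there is a point $z$ with
\[
|z|\le t^{9/10},\qquad|\tilde\phi(z)|\le t^3.
\]
If $t\le N^{-10}$, we may also require that $s_{\min}(D\tilde\phi(z))\ge t^{6/5}/2$.
\end{lm}
\begin{proof}
Let $V$ be spanned by the right singular vectors of $J$ with singular values at least $\lambda$. Let $r$ be its codimension and $P$ the orthogonal projection onto $JV$. With high probability, $|Pg|\le2$ and $\|W\|\le3\sqrt p$. On this event, consider
\[
T(z)=z-(J|_V)^{-1}P\tilde\phi(z),\qquad z\in V,\quad|z|\le t^{9/10}.
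\]
We have $\|DT\|\le Ct^{9/10}/\lambda\le1/2$ and $|T(0)|\le3t/\lambda\le t^{9/10}/2$. So $T$ has a unique fixed point $z=z(Pg,W)$, and $P\tilde\phi(z)=0$.

Suppose that $t\le N^{-10}$, and let $z_0=z(Pg,0)$. Then $|z-z_0|\le2t\|W\||z|/\lambda\le t^{9/5}$. Hence $D\tilde\phi(z)=D\phi(z_0)+tW+O(t^{9/5})$, where $z_0$ is independent of $W$. For any fixed matrix $Q$ and a standard Gaussian matrix $G$, one has $\PP(s_{\min}(Q+G)\le y)\le2.35\sqrt n\,y$ \cite[Thm 3.3]{SST}. So the requirement on $s_{\min}$ fails with probability $O(nt^{1/5})=o(1)$.

So far we have imposed an event of probability at least $1/2$ that depends only on $(Pg,W)$. The remaining equations read $P^\perp\tilde\phi(z)=t(P^\perp g+y)$, where $y=t^{-1}P^\perp(\phi(z)+tWz)$ is a function of $(Pg,W)$. Since $P^\perp Jz=0$, we have $|y|\le t^{1/5}+Ct^{4/5}\le2t^{1/5}$. The vector $P^\perp g$ is independent of $(Pg,W)$. It lies in a cube of side $t^2/\sqrt n$ centered at $-y$ with probability at least $(t^2/\sqrt{2\pi})^re^{-5nt^{2/5}}$, and then $|\tilde\phi(z)|\le t^3$. As $r\le C\lambda n$ and $t^{2/5}\le\lambda$, the lemma follows.
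\end{proof}

\subsection{Improving Many Approximate Solutions}

We must show that the event of Lemma \ref{lm:step} occurs for many particles at once. The following lemma does so at the cost of raising its probability to a fixed power. It is in the spirit of the Gaussian H\"older inequalities of \cite{CDP}.

\begin{lm}\label{lm:select}
Let $(\sigma_i)_{i\in\mathcal I}$ be a finite family on $S^{N-1}$, with at most $m$ members in any ball of radius $\rho\le1$. Let $\hat f$ be a system with mixture $q^p$, $p\ge2$. Let $A_i$ be an event of probability at least $u>0$ that depends only on $\hat f(\sigma_i)$ and $D\hat f(\sigma_i)$. There is $\theta=C_p\rho^{-2p^2}$ such that, with $m'=(5/\rho)^pm$, for all $y>0$,
\[
\PP\Big(2m'+\sum_i\mathbf 1_{A_i}\le e^{-y}u^\theta|\mathcal I|\Big)\le e^{-y/\theta}.
\]
\end{lm}
\begin{proof}
The coefficients of $\hat f$ form a standard Gaussian vector $G\in\R^n\otimes(\R^N)^{\otimes p}$. Let $\Pi_i=\mathrm{Id}\otimes(\mathrm{Id}-\sigma_i\sigma_i^T)^{\otimes p}$ and $P_i=\mathrm{Id}-\Pi_i$. Since $p\ge2$, the value and first derivatives of $\hat f$ at $\sigma_i$ pair $G$ with tensors that have at least one factor $\sigma_i$. So $A_i$ depends only on $P_iG$.

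Let $\delta=c_p\rho^{p^2}$ with $c_p$ small. We claim that, for any unit tensor $T$, at most $m'$ indices satisfy $|\Pi_iT|\le\delta$. The part of the sphere within $\rho/2$ of a subspace of dimension at most $p$ is covered by $(5/\rho)^p$ balls of radius $\rho$. If the claim failed, we could therefore find such indices, labeled $0,\ldots,p$, with each $\sigma_l$ at distance at least $\rho/2$ from the span of the previous ones. Their Gram determinant is at least $(\rho/2)^{2p}$, so the dual basis $(\sigma_l^*)$ has norms at most $C\rho^{-p}$.

Put $E_l=\sigma_l(\sigma_l^*)^T$ for $1\le l\le p$, and $E_0=\mathrm{Id}-\sum_{l\ge1}E_l$. Then $E_l\sigma_k=0$ whenever $k\ne l$, and
\[
T=\sum_{l_1,\ldots,l_p=0}^p(\mathrm{Id}\otimes E_{l_1}\otimes\cdots\otimes E_{l_p})T.
\]
Each term omits some index $k\in\{0,\ldots,p\}$, and is unchanged when $T$ is replaced by $\Pi_kT$. Thus $1\le C\rho^{-p^2}\delta$, which is false for small $c_p$. This proves the claim.

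Let $\theta=4/\delta^2$. Realize $G$ as the value at time $1$ of a Brownian motion $B$, and let $u_i(t)=\PP(A_i\mid B_t)$. For $t<1$ this is a smooth positive function of $(t,P_iB_t)$, so $\td u_i=u_i\,a_i\cdot\td B$ with $a_i=P_ia_i$. Define
\[
\mathcal W=2m'+\sum_iu_i^\theta,\qquad\pi_i=\frac{u_i^\theta}{\mathcal W},\qquad\bar a=\sum_i\pi_ia_i,\qquad S=\sum_i\pi_i|a_i|^2.
\]
We have $\pi_i\le1/(2m')$ and $\sum\pi_i\le1$. The claim then gives $\sum\pi_i|P_iT|^2\le1-\delta^2/2$ for every unit $T$. By the Cauchy--Schwarz inequality, $|\bar a|^2\le(1-2/\theta)S$. It\^o's formula gives $\td\mathcal W/\mathcal W=\theta\bar a\cdot\td B+\frac12\theta(\theta-1)S\,\td t$. The drift of $\mathcal W^{-1/\theta}$ is therefore
\[
\tfrac12\mathcal W^{-1/\theta}\big[(\theta+1)|\bar a|^2-(\theta-1)S\big]\le0.
\]
So $\mathcal W^{-1/\theta}$ is a bounded supermartingale. Since $\mathcal W_0\ge u^\theta|\mathcal I|$ and $\mathcal W_1=2m'+\sum\mathbf 1_{A_i}$, the lemma follows from Markov's inequality.
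\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
The statements about $\Sigma$ are in Lemma \ref{lm:Sigma}, and only the lower bound on $\mathcal V_N$ remains. We construct families of particles $\mathcal I_k$ on which $|f_k|\le t_k^{6/5}$, starting from the family $\mathcal I_0$ of Lemma \ref{lm:particles}. The family $\mathcal I_k$ will be independent of $\hat f_k,\hat f_{k+1},\ldots$.

At stage $k$, condition on the $U_j$ and on $f_0,\hat f_0,\ldots,\hat f_{k-1}$. For each particle, consider the event of Lemma \ref{lm:step} with $\phi=f_k\circ\pi$ and $t=t_k$. By Lemma \ref{lm:singular}, it has probability at least
\[
u_k=\exp\big(-Cn(t_k^{1/20}+N^{-1/5})\log(1/t_k)\big).
\]
We discard the particle if the event fails, and otherwise move it to $\pi(z)$. At the new position, the Taylor remainder of $\hat f_k$ gives
\[
|f_{k+1}|\le t_k^3+Ct_k^{14/5}\le t_k^{27/10}.
\]
For $k<k_N$ this is at most $t_{k+1}^{6/5}$, so the construction continues.

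At the last stage $t=t_{k_N}\le N^{-10}$. The derivative of $f_{k_N+1}\circ\pi$ at $z$ then has least singular value at least $t^{6/5}/2-Ct^{19/10}\ge t^{6/5}/3$. The Newton map with this derivative frozen is a contraction of the ball of radius $6t^{3/2}$ about $z$. That ball thus contains an exact zero of $F$.

Each particle moves by less than $\rho$ in total. So particles with the same label give different zeros, and at every stage each ball of radius $\rho$ holds at most $m$ particles. Lemma \ref{lm:select} with $y=\sqrt N$ shows that, with high probability, for all $k\le k_N$,
\begin{equation}\label{eq:recursion}
|\mathcal I_{k+1}|\ge e^{-\sqrt N}u_k^\theta|\mathcal I_k|-2m'.
\end{equation}
By the choice of $\tau_0$,
\[
\theta\sum_k\log\frac1{u_k}\le Cn\rho^{-2p^2}\Big(\tau_0^{1/20}\log\frac1{\tau_0}+N^{-1/5}\log N\Big)=o_\rho(1)N.
\]
By Lemma \ref{lm:particles}, $m'/|\mathcal I_0|\le e^{-c_0N/2}$ for small $\rho$. It follows by induction that the last term of \eqref{eq:recursion} is always less than half of the first. We conclude that, with high probability,
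\[
\sum_{j\le M}\#\{\sigma\in S_j:F(\sigma)=0\}\ge Me^{N(\Sigma-o_\rho(1))}.
\]
By \eqref{eq:crofton}, the left side has conditional mean $2M\mathcal V_N$ given $F$. So it is at most $NM\mathcal V_N$ with high probability. Letting $\rho\to0$ completes the proof.
\end{proof}

\section{Equations of a Single Degree}

We solve \eqref{eq:vstar} by exhibiting an optimizer. Suppose that $\xi'(0)=0$. Fix a number $v$ and a continuous candidate $L_*$ that is positive on $[0,1)$, and put
\[
K_*=K_{L_*},\qquad D(q)=\frac v{K_*(0)^2}+\int_0^q\frac{\xi'}{K_*^2},\qquad R=\frac1{\alpha L_*^2}-\frac{(\xi')^2}{K_*^2}-\xi''D.
\]
For $L\in\mathcal L$, let $\chi=L_*^2/L$. The map $L\mapsto K_L(q)$ is integration against a positive measure. So the Cauchy--Schwarz inequality gives $1/K_L\le K_\chi/K_*^2$. By Fubini's theorem,
\begin{equation}\label{eq:certificate}
\int_0^1\Big(\frac1{\alpha L}-\frac{\xi'}{K_L}\Big)\td q-\frac v{K_L(0)}\ge\int_0^1\chi R\,\td q,
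\end{equation}
with equality if $L=L_*$. If the right side is nonnegative for all $L$, then $v_*(\alpha)\ge v$.

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
First let $\xi=q^p$ with $p\ge3$. Take $\alpha=1$, $v=\log p$ and $L_*=1-q$. Then $K_*=1-q^p$ and $R=f''$, where
\[
f(q)=\log\frac{1-q^p}{1-q}-q+(1-v)q^p.
\]
This function is smooth on $[0,1]$, and $f(0)=f'(0)=f(1)=0$. Moreover,
\[
\frac{f'(q)}{pq^{p-1}}=1-v+\frac1p\sum_{j=2-p}^1\frac{q^j-1}{1-q^p}.
\]
The terms $j=\pm1$ add up to $(1-q)/(q+q^2+\cdots+q^p)$, which is decreasing. Each term with $j\le-2$ is decreasing, by the convexity of $y\mapsto y^{j/p}$. So $f$ is a concave function of $q^p$, and $f\ge0$.

Since $L$ is concave and positive, $\chi=(1-q)^2/L$ is convex, with $\chi(1)=\chi'(1)=0$. Two integrations by parts give $\int\chi f''=\int f\,\td\chi'\ge0$. Thus $v_*(1)\ge\log p$. Now let $v<v_*(1)$ be arbitrary. Lemma \ref{lm:Sigma}(1) and the choice $\zeta=\delta_0$ in \eqref{eq:Sigma} give $v_*(1)-v\le2\Sigma\le\log p-v$. Both claims follow.

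Next let $\xi=q^2$ and $\alpha<1$. Define a smooth increasing bijection $\phi=\phi(q)$ of $[0,1]$, and a function $t=t(q)$, by
\[
q=\phi\exp\Big(-\int_\phi^1\frac{3\alpha s(1-s)}{2-3\alpha s^2+\alpha s^3}\,\td s\Big),\qquad t=\frac{3\alpha\phi^2}{2(1-\alpha\phi^3)}.
\]
Then $q\phi'/\phi=1-t(1-\phi)$. Let $L_*$ solve $qL_*'=-tL_*$ with $L_*(0)=1$, and let $v$ be the right side of \eqref{eq:quad}. We claim that
\[
K_*=\frac{2qL_*}\phi,\qquad D=\frac{\alpha^{-1}-\phi^2}{2L_*^2}.
\]
Both sides of the first identity have derivative $2qL_*'$, and they agree at $q=1$. Both sides of the second have derivative $\phi^2/(2qL_*^2)$, and they agree at $q=0$ by the choice of $v$. It follows that $R=0$.

It remains to check that $L_*$ is concave, that is, that $tL_*/q$ is nondecreasing. We have $t(1-\phi)\le\frac{3\phi^2}{2(1+\phi+\phi^2)}\le\frac\phi2$. Using this twice,
\[
\begin{aligned}
q\frac{\td}{\td q}\log\frac{tL_*}q&=1+t(4\phi-3)-2t^2\phi(1-\phi)\\
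&\ge1-t(1-\phi)(3-\phi)\ge1-\frac{\phi(3-\phi)}2\ge0.
\end{aligned}
\]
So $L_*\in\mathcal L$, and \eqref{eq:certificate} proves \eqref{eq:quad} for $\alpha<1$. Exchanging infima in \eqref{eq:vstar} gives $v_*(1)=\lim_{\alpha\uparrow1}v_*(\alpha)$, so \eqref{eq:quad} also holds at $\alpha=1$. There the integral equals $\int_0^1\frac{6s\,\td s}{3-(1-s)^2}=\sqrt3\log(2+\sqrt3)-3\log\frac32$.
\end{proof}

\begin{rem}
In our normalization, the error $E=|F|^2/n$ of the Hessian descent of \cite{MonSub1} at radius $\sqrt q$ is governed, for $\alpha<1$, by
\[
E'=-\min_{m>0}\Big\{\frac1{\alpha m}-\frac{\xi'}{1+m\xi'}+m\xi''E\Big\},\qquad E(0)=v.
\]
When $R=0$, the function $E=(K_*-\xi'L_*)^2D$ solves this equation, with minimizer $m=L_*/(K_*-\xi'L_*)$. It first vanishes at $q=1$. For quadratic forms, the threshold of that algorithm is therefore the satisfiability threshold \eqref{eq:quad}.
\end{rem}

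\appendix
\section{Computations on Finite Cascades}\label{appendix}

This appendix proves the three facts about $\Lambda_\kappa$ that were used for Theorem \ref{thm:free}.

\subsection{Gaussian Integrals on a Cascade}

Fix $0=m_0<m_1<\cdots<m_{r+1}=1$. Let $(w_\gamma)_{\gamma\in\mathbb N^r}$ be the Ruelle cascade with parameters $m_1,\ldots,m_r$, and let $\gamma\wedge\gamma'\in\{0,\ldots,r\}$ be the depth of the last common ancestor. Attach independent Gaussian marks to the vertices, including the root. Let $T(\gamma)$ be a function $T_r$ of the marks on the path to $\gamma$, with $\E|T_r|+\E e^{T_r}<\infty$. Define $T_{l-1}=m_l^{-1}\log\E_le^{m_lT_l}$, where $\E_l$ integrates the mark at depth $l$.

We use the following consequences of the Bolthausen--Sznitman invariance; see \cite{RPC} and \cite[Sec.~2.3, Ch.~4]{Panchenkobook}. First,
\begin{equation}\label{eq:rpc}
\E\log\sum_\gamma w_\gamma e^{T(\gamma)}=\E T_0,\qquad\E\Big|\log\sum_\gamma w_\gamma e^{T(\gamma)}-T_0\Big|\le C(m_1,\ldots,m_r).
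\end{equation}
Indeed, the quantity in the absolute value is a difference of two variables, each distributed as the logarithm of the total mass of the unnormalized cascade. Second, two leaves sampled from the weights tilted by $e^{T(\gamma)}$ satisfy $\gamma\wedge\gamma'=l$ with averaged probability $m_{l+1}-m_l$.

For quadratic $T_r$ the recursion is explicit, as in \cite{TalagrandSph} and \cite[App.~A]{Adhikari}. If $z$ is standard Gaussian, and $\lambda$ and $\lambda+ms$ have the same sign, then
\begin{equation}\label{eq:gauss}
\frac1m\log\E\exp\Big(-\frac{m(y+\sqrt s\,z)^2}{2\lambda}\Big)=-\frac{y^2}{2(\lambda+ms)}-\frac1{2m}\log\frac{\lambda+ms}\lambda.
\end{equation}

Let $\nu=\sum_{l=0}^r(m_{l+1}-m_l)\delta_{k_l}$ with $0\le k_0\le\cdots\le k_r<\kappa$, and put $\lambda_l=\lambda(k_{l-1})$ for $1\le l\le r+1$. Then $\lambda_{r+1}=\kappa-k_r$ and $\lambda_l=\lambda_{l+1}+m_l(k_l-k_{l-1})$. Integrating \eqref{eq:Lambda} piece by piece gives
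\begin{equation}\label{eq:discrete}
\Lambda_\kappa(\nu)=\frac{k_0}{\lambda_1}+\sum_{l=1}^r\frac1{m_l}\log\frac{\lambda_l}{\lambda_{l+1}}+\log\frac{\lambda_{r+1}}\kappa.
\end{equation}

\begin{lm}\label{lm:cascade}
Suppose that $k_r\le\kappa-\ep$. Let $(g_\gamma)$ be centered Gaussian with covariance $k_{\gamma\wedge\gamma'}$. Then
\[
\E\log\sum_\gamma w_\gamma\,\E_z\exp\Big(-\frac{(g_\gamma+\sqrt{\kappa-\ep-k_r}\,z)^2}{2\ep}\Big)=-\frac12\Lambda_\kappa(\nu)-\frac12\log\frac\kappa\ep.
\]
\end{lm}
\begin{proof}
By \eqref{eq:gauss} with $m=1$, we have $T(\gamma)=-g_\gamma^2/2\lambda_{r+1}-\frac12\log(\lambda_{r+1}/\ep)$. Step $l$ of the recursion replaces $\lambda_{l+1}$ by $\lambda_l$ in the quadratic term, and subtracts $\frac1{2m_l}\log(\lambda_l/\lambda_{l+1})$. The root has variance $k_0$. The result follows from \eqref{eq:rpc} and \eqref{eq:discrete}.
\end{proof}

\subsection{Convexity and the Linear Model}

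\begin{lm}\label{lm:convex}
Let $\nu,\nu'$ have compact support in $[0,\kappa)$ and quantile functions $k,k'$. Let $\nu$ be finitely supported, and let $\lambda$ be its function \eqref{eq:Lambda}. Then
\[
\Lambda_\kappa(\nu')\ge\Lambda_\kappa(\nu)+\int_0^1\big(k'(u)-k(u)\big)\int_0^{k(u)}\lambda(t)^{-2}\,\td t\,\td u.
\]
\end{lm}
\begin{proof}
By continuity we may assume that $k$ and $k'$ are step functions for the same partition $(m_l)$. Since $\lambda(t)=\kappa-\int_0^1\max(k(u),t)\,\td u$, the last term in the statement is the derivative of $\Lambda_\kappa$ at $k$ in the direction $k'-k$. It suffices to show that $\Lambda_\kappa$ is convex on this segment.

Put $c_l=1/m_{l-1}-1/m_l>0$ for $2\le l\le r+1$, so that $\sum c_l=1/m_1-1$. We have
\[
\Lambda_\kappa=\frac{k_0}{\lambda_1}+\frac{\log\lambda_1}{m_1}-\sum_lc_l\log\lambda_l-\log\kappa,\qquad k_0=\kappa-\frac{\lambda_1}{m_1}+\sum_lc_l\lambda_l.
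\]
Each $\lambda_l$ is affine on the segment, say with slope $a_l$. The second derivative is
\[
\frac{2k_0a_1^2}{\lambda_1^3}+\frac1{\lambda_1^2}\Big(\frac{a_1^2}{m_1}-2a_1\sum_lc_la_l\Big)+\sum_l\frac{c_la_l^2}{\lambda_l^2}.
\]
As $k_0\ge0$ and $\lambda_l\le\lambda_1$, this is at least $\lambda_1^{-2}\big(a_1^2+\sum_lc_l(a_l-a_1)^2\big)\ge0$.
\end{proof}

\begin{lm}\label{lm:linear}
Let $h(u)=h_l$ on $[m_l,m_{l+1})$, with $0\le h_0\le\cdots\le h_r$. Let $Y_\gamma\in\R^N$ have independent Gaussian coordinates with covariance $h_{\gamma\wedge\gamma'}$. For every $\zeta\in\mathcal M$ with quantile function $q$,
\[
\frac1N\E\log\sum_\gamma w_\gamma\int e^{\sqrt NY_\gamma\cdot\sigma}\,\td\sigma-\frac{h_r}2\le\frac12\Big(\Lambda_1(\zeta)-\int_0^1hq\,\td u\Big)+o(1).
\]
\end{lm}
\begin{proof}
For $B>B_0=\sum_{l=1}^rm_l(h_l-h_{l-1})$, define $1/\lambda_l=B-\sum_{i=l}^rm_i(h_i-h_{i-1})$ for $1\le l\le r+1$, and
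\[
k_0=h_0\lambda_1^2,\qquad k_l-k_{l-1}=(h_l-h_{l-1})\lambda_l\lambda_{l+1}.
\]
The quantity $k_r+1/B$ tends to $\infty$ as $B\downarrow B_0$ and to $0$ as $B\to\infty$. Choose $B$ so that it equals $1$; then $B\ge1$. The $\lambda_l$ are now those of the measure $\nu$ with atoms $k_l$, for $\kappa=1$. Also $h_l=D(k_l)$, where $D(t)=\int_0^{t\wedge k_r}\lambda^{-2}$.

We compare with a Gaussian integral, following \cite{TalagrandSph}. The average of $e^{y\cdot\sigma}$ over a centered sphere increases with the radius. Hence
\[
e^{|y|^2/2B}\ge\PP(\chi_N^2\ge BN)\int e^{\sqrt Ny\cdot\sigma}\,\td\sigma,
\]
and the probability equals $\exp(-\frac N2(B-1-\log B)+o(N))$. The recursion for $T_l$ is monotone, so we may bound it using \eqref{eq:gauss}, starting from $\lambda=-B$. By \eqref{eq:discrete}, the left side in the lemma is at most $\frac12(\Lambda_1(\nu)+B-1-h_r)+o(1)$.

Since $\lambda'(t)=-\nu([0,t])$, integration by parts gives
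\[
h_r-\int_0^1hk\,\td u=-\int_0^1\lambda'(t)\,(tD(t))'\,\td t=\frac{k_r}{1-k_r}=B-1.
\]
The bound is therefore $\frac12(\Lambda_1(\nu)-\int hk)+o(1)$. By Lemma \ref{lm:convex}, $\Lambda_1(\nu)-\int hk\le\Lambda_1(\zeta)-\int hq$.
\end{proof}

\end{document}
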